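\documentclass[11pt]{amsart}
\usepackage[paper=a4paper,left=30mm,width=150mm,top=25mm,bottom=25mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\title{On the Gross--Stark conjecture for families of Galois representations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\newtheorem{thm}{Theorem}
\newtheorem{lma}{Lemma}
\newtheorem{prp}{Proposition}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Zp}{\mathbb{Z}_p}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Qp}{\mathbb{Q}_p}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\N}{\mathrm{N}}
\newcommand{\dets}{\operatorname{det}^*}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Det}{Det}
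\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ulim}{ulim}

\begin{document}

\begin{abstract}
The Gross--Stark conjecture, proved in rank one by Dasgupta--Darmon--Pollack and Ventullo, gives the leading term at a trivial zero of the $p$-adic $L$-function of a totally odd character of a totally real field. We extend it to all continuous, finitely ramified, totally odd Galois representations over complete local rings, and to all directions in which they can be deformed. Artin representations need not be dense in such families. We show that the Artin $L$-values at $s=0$ nevertheless determine exactly one $p$-adic $L$-function on all of them, and that it satisfies an integral Gross--Stark formula at every trivial zero. No hypothesis is made on $p$, on the order of the zero, on $\mu$-invariants or on regulators.
\end{abstract}

\maketitle
\tableofcontents

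\section{Introduction}

Throughout, $F$ is a totally real field of degree $d$ and $p$ is a prime, possibly $2$. We regard $\overline{\Q}$ as a subfield of both $\mathbb C$ and $\overline{\Q}_p$. For a place $v$ of $F$ we write $G_v$ for a decomposition group and, if $v$ is finite, $\phi_v$ for a geometric Frobenius element. We fix a finite set $T$ of primes not dividing $p$, two of which have different residue characteristics. The letter $S$ always denotes a finite set of places, disjoint from $T$, containing those above $p\infty$.

A representation of $G_F$ is \emph{totally odd} if every complex conjugation acts as $-1$. If $V$ is a totally odd Artin representation unramified outside $S$, then
\[
L_{S,T}(V,s)=\prod_{v\notin S}\det(1-\N v^{-s}\phi_v|V)^{-1}\prod_{v\in T}\det(1-\N v^{1-s}\phi_v|V)
\]
vanishes at $s=0$ to order $r=\sum_{v\in S}\dim V^{G_v}$. By the Siegel--Klingen theorem,
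\[
L^*_{S,T}(V):=\lim_{s\to0}L_{S,T}(V,s)\prod_{v\in S,\ v\nmid\infty}(s\log \N v)^{-\dim V^{G_v}}
\]
is a nonzero algebraic number. Gross \cite{Gr1} conjectured that the $p$-adic $L$-function of $V$ begins at $s=0$ with $s^r$ times $L^*_{S,T}(V)$ times a $p$-adic regulator of $S$-units.

For characters with $r=1$ this was proved by Dasgupta, Darmon and Pollack \cite{DDP} under two hypotheses, which Ventullo \cite{Ve} removed. Dasgupta, Kakde and Ventullo \cite{DKV} then treated all $r$. Gross's integral refinement \cite{Gr2} replaces the cyclotomic twists by arbitrary abelian ones. It was proved in rank one for odd $p$ in \cite{DK2}. In general, for CM extensions, it follows from the minus part of the equivariant Tamagawa number conjecture for abelian extensions, which Dasgupta, Kakde and Silliman \cite{DKS} proved over $\Z$, building on \cite{DK1,DKSW,BBDS}. For non-abelian extensions and odd $p$, Burns \cite{Bu2} obtained that conjecture assuming $\mu=0$ and the non-vanishing of Gross's regulator. It is also known for odd $p$ when the Sylow $p$-subgroup is abelian \cite{Ni,DKS}.

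The Gross--Stark formulas above have two restrictions in common:
\begin{itemize}
\item One expands about a representation with finite image.
\item One moves in a family in which such representations are dense, so that the $p$-adic $L$-function can be defined by interpolation.
\end{itemize}
We will remove both.

By a \emph{family} we mean a finite free module $M$ over a complete Noetherian local ring $A$ with finite residue field of characteristic $p$, with a continuous totally odd action of $G_F$ unramified outside $S$. We call $M$ an \emph{Artin lattice} if the image is finite and $A=O$ is the ring of integers of a finite extension of $\Qp$. Other examples are totally odd representations over $\Z/p^m$, which need not lift to characteristic zero; universal totally odd deformations; and the Tate twist of Ramakrishna's even representation onto $SL_2(\Z_3)$ \cite{Ra}. A \emph{tower} is a Galois CM extension $\cK/F$ which is unramified outside $S$, contains $\mu_{p^\infty}$, and is pro-$p$ over a finite extension of $F$. Every family is split by a tower.

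\medskip
\textbf{Definition.} A \emph{$p$-adic $L$-function} is a rule assigning to each $S$ and each family $M$ over each $A$ an element $\cL_S(M)\in A$, such that:
\begin{itemize}
\item[(L1)] $\cL_S(M)=2^{-d\rk M}L_{S,T}(M,0)$ if $M$ is an Artin lattice.
\item[(L2)] $\cL_{S\cup\{v\}}(M)=\det(1-\phi_v|M)\,\cL_S(M)$ for $v\notin S\cup T$.
\item[(L3)] For each $S$ and each tower $\cK$ there is a square matrix $\Phi$ over $\Zp[[\Gal(\cK/F)]]$ such that $\cL_S(M)=\det(\Phi|M)$ for all $M$ split by $\cK$.
\end{itemize}
If $\Phi$ has size $l$, then $\det(\Phi|M)$ means the determinant over $A$ of $\Phi$ acting on $M^l$. For $M$ of rank one, (L3) says that $\cL_S$ is given by a measure, which must be the smoothed measure of Deligne and Ribet \cite{DR}. The definition makes no reference to units or Selmer groups.

\medskip
A \emph{trivial zero of order $r$} is a family $M$ together with vectors $x_i\in M^{G_{v_i}}$ for $1\le i\le r$. Here the $v_i$ are finite places in $S$, not necessarily distinct, and the vectors attached to any one place must be part of a basis of $M$. A \emph{deformation} of $M$ is a family $M'$ over a ring $A'$, with an ideal $I$ such that $A'/I=A$ and $M'/IM'=M$. Lifting $x_i$ to $x_i'\in M'$, we get a class
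\[
\kappa(x_i)=[\sigma\mapsto \sigma x_i'-x_i']\in H^1(G_{v_i},M\otimes_A I/I^2).
\]
We also have the class $\kappa_{ur}x_i\in H^1(G_{v_i},M)$, where $\kappa_{ur}$ is the unramified additive character with $\kappa_{ur}(\phi_v^{-1})=1$. In Section 2 we recall the group $H^2_c(M)$ and the boundary maps $\partial:H^1(G_v,M\otimes J)\to H^2_c(M)\otimes J$, for $v\in S$ and $J$ a finitely generated $A$-module. Our main result is the following.

\begin{thm}
For all $F$, $p$ and $T$ there is exactly one $p$-adic $L$-function $\cL$. Put $L_{p,S}(M)=2^{d\rk M}\cL_S(M)$. To every trivial zero $(M,x_1,\dots,x_r)$ one can attach an alternating $r$-linear form $\varepsilon:H^2_c(M)^r\to A$, compatibly with extension of scalars, so that the following hold.
\begin{itemize}
\item[i.] For every deformation $M'$ of $M$ we have $L_{p,S}(M')\in I^r$, and
\[
L_{p,S}(M')\equiv\varepsilon\big(\partial\kappa(x_1),\dots,\partial\kappa(x_r)\big)\pmod{I^{r+1}}.
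\]
\item[ii.] If $M$ is an Artin lattice, then
\[
\varepsilon\big(\partial(\kappa_{ur}x_1),\dots,\partial(\kappa_{ur}x_r)\big)=\lim_{s\to0}\frac{L_{S,T}(M,s)}{\prod_i s\log \N v_i}.
\]
\end{itemize}
\end{thm}

Thus the forms $\varepsilon$ interpolate the Rubin--Stark elements along the locus of trivial zeros. To see the classical shape of the theorem, let $M$ be an Artin lattice split by a CM field $K$ unramified outside $S$, and let the $x_i$ run through bases of all the $M^{G_v}$. The $O$-dual of $H^2_c(M)$ is
\[
\mathcal U_M=\Hom_{O[\Gal(K/F)]}(M,O\otimes \cO_{K,S,T}^\times),
\]
where $\cO_{K,S,T}^\times$ is the group of $S$-units congruent to $1$ at the primes above $T$. Let $u_1,\dots,u_r$ be a basis of $\mathcal U_M$, viewed as Kummer classes. In terms of the local Tate pairings, the theorem says that
\begin{equation}\label{explicit}
L_{p,S}(M')\equiv\frac{L^*_{S,T}(M)}{\det\big(\langle\kappa_{ur}x_i,u_j\rangle_{v_i}\big)}\,\det\big(\langle\kappa(x_i),u_j\rangle_{v_i}\big)\pmod{I^{r+1}},
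\end{equation}
and that the fraction lies in $O$. If $M$ has rank one and $M'$ is its cyclotomic deformation, the quotient of the two determinants is $\det(-\log_p \mathrm{Norm}_{v_i}u_j)/\det(\mathrm{ord}_{v_i}u_j)$ when the $v_i$ divide $p$. Then \eqref{explicit} is the theorem of \cite{Ve} for $r=1$ and of \cite{DKV} in general, with the signs of the latter.

We do not give a new proof of the abelian case, since \cite{DKS} is one of our inputs. Nor do we say anything about the terms after the leading one, or prove that the regulator is nonzero. In the cyclotomic direction at an Artin point, non-vanishing follows from the $p$-adic Schanuel conjecture, a proof of which has been announced by OpenAI (see the introduction of \cite{VP}). We make no use of this.

In Section 2 we represent the Selmer complex by a square matrix. Assuming that this matrix can be normalized to match all Artin $L$-values (Theorem 2), we construct $\cL$ and prove i.\ and ii. In Section 3 we find a twist by auxiliary tame characters after which the matrix is invertible modulo $p$. This replaces the hypothesis $\mu=0$, and we use it first to prove that $\cL$ is unique. In Section 4 we use it again to prove Theorem 2.

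\medskip
\emph{Sources of the method.} The existence of $\cL$ is predicted by the conjectures of Fukaya and Kato \cite{FK}. The passage from a determinant to a congruence in \S2.3 follows Burns \cite{Bu1}. The auxiliary primes are chosen in the manner of Taylor and Wiles, and the use of an ultrafilter to pass to the limit is borrowed from Scholze \cite{Sch}. Section 4 follows the strategy of Burns and Kato, as carried out by Ritter and Weiss \cite{RW2} and by Kakde \cite{Ka} for odd $p$ and $\mu=0$. Lemmas 4 and 5 are forms of the M\"obius--Wall congruences of \cite{RW2,RW1}, and the proof of Lemma 5 is essentially that of \cite{RW1}. The logarithmic argument in \S4.3 goes back to Oliver \cite{Ol} and Taylor \cite{Ta}.

\section{Selmer complexes and the abelian case}

\subsection{Presentations}
Fix $S$ and a tower $\cK$, with complex conjugation $c$. Put $\cG=\Gal(\cK^+/F)$ and $\Lambda=\Zp[[\cG]]$. The group $\cG$ is topologically finitely generated, and $\Lambda$ is semilocal. Hence every invertible matrix over $\Lambda$ is a product of elementary matrices and a matrix $\mathrm{diag}(u,1,\dots,1)$, and units lift from quotients of $\Lambda$.

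Let $\cN:G_F\to\Zp^\times$ be the inverse of the cyclotomic character, so that $\cN(\phi_v)=\N v$. The map $\sigma\mapsto\cN(\sigma)^{-1}\sigma$ identifies $\Zp[[\Gal(\cK/F)]]/(1+c)$ with $\Lambda$. A family $M$ split by $\cK$ is thus a $\Lambda$-module, and $\det(\Phi|M)=\det\rho(\Phi)$, where $\rho$ is the representation $M\otimes\cN$ of $\cG$.

Let $\Gamma=\Gal(F_\infty/F)$ be the group of the cyclotomic $\Zp$-extension, and $\gamma:G_F\to\Gamma$ the projection. The character $\cN$ is the product of an odd character of finite order and a character of $\Gamma$. For a totally odd Artin representation $V$, we have $L_{S,T}(V\otimes\xi,0)\neq0$ for almost all finite order characters $\xi$ of $\Gamma$. Finally, an element of $O[[\Gamma]]$ that vanishes at infinitely many characters is zero. We refer to the use of these three facts as \emph{cyclotomic continuation}.

Let $G_\Sigma$ be the Galois group of the maximal extension of $F$ unramified outside $\Sigma=S\cup T$. Using normalized continuous cochains, define a complex $R\Gamma_c(M)$ by
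\[
R\Gamma_c(M)^i=C^i(G_\Sigma,M)\oplus\bigoplus_{v\in S}C^{i-1}(G_v,M),\qquad d(a,b)=(da,\mathrm{res}\,a-db).
\]
Write $H^i_c(M)$ for its cohomology, and put $\partial b=(0,b)$. Given a deformation of $M$ and $x\in M^{G_v}$, the definition shows that the connecting map $H^1_c(M)\to H^2_c(M\otimes I/I^2)$ satisfies
\begin{equation}\label{bock}
\partial x\longmapsto-\partial\kappa(x).
\end{equation}

At a real place, $C^\bullet(G_v,M)$ is the complex $M\xrightarrow{-2}M\xrightarrow{0}M\xrightarrow{-2}\cdots$, which is the direct sum of its parts in degrees $\le1$ and $\ge2$. Let $R\Gamma_+(M)$ be defined like $R\Gamma_c(M)$, but using only the second summand at real places. Then \eqref{bock} still holds at finite places, and there is an exact sequence
\begin{equation}\label{real}
0\to[M\xrightarrow{2}M]^d\to R\Gamma_c(M)\to R\Gamma_+(M)\to0.
\end{equation}
Here and below, two-term complexes are placed in degrees $1$ and $2$. A \emph{presentation} is a square matrix $\Phi$ over $\Lambda$ together with a quasi-isomorphism $[\Lambda^l\xrightarrow{\Phi}\Lambda^l]\to R\Gamma_+(\Lambda)$.

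\begin{lma}
\begin{itemize}
\item[i.] Presentations exist, and each one gives functorial quasi-isomorphisms $[M^l\xrightarrow{\Phi}M^l]\to R\Gamma_+(M)$. Any two differ by adding identity blocks and changing bases. In particular, their determinants differ by $\det(u|M)$ for some $u\in\Lambda^\times$ independent of $M$.
\item[ii.] $R\Gamma_c$ is represented in the same way by a matrix $\Phi_c=\left(\begin{smallmatrix}2\cdot1_d&*\\0&\Phi\end{smallmatrix}\right)$.
\item[iii.] If $v\notin\Sigma$, there is a presentation for $S\cup\{v\}$ that acts on each $M$ as $\left(\begin{smallmatrix}1-\phi_v&*\\0&\Phi\end{smallmatrix}\right)$.
\end{itemize}
\end{lma}
\begin{proof}
By \cite[\S1.6]{FK}, $R\Gamma_c(\Lambda)$ is perfect and commutes with derived base change. By \eqref{real}, so does $R\Gamma_+(\Lambda)$.

Let $M$ be a finite $\Lambda$-module. Since $S$ contains a finite place, $H^0_+(M)=0$. By the Poitou--Tate theorems \cite[I.4.10]{Mi}, the map $H^i(G_\Sigma,M)\to\bigoplus_{v\in S}H^i(G_v,M)$ is bijective for $i\geq3$, and is surjective for $i=2$ because $T\neq\emptyset$. So $H^i_+(M)=0$ for $i\geq3$. The global Euler characteristic of $M$ is $(|M[2]|/|M|)^d$, and the local ones at the finite places of $S$ have product $|M|^{-d}$. Each real place has $|H^2(G_v,M)|=|M[2]|$. Therefore $|H^1_+(M)|=|H^2_+(M)|$.

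Applying this to the simple modules, we see that the minimal complex of projectives representing $R\Gamma_+(\Lambda)$ is $[P^1\to P^2]$ with $P^1\cong P^2$. The presentations are exactly the free complexes obtained from it by adding a complex $[P\xrightarrow{1}P]$. This proves i. Part ii.\ follows from \eqref{real}, and iii.\ from the localization triangle $[M\xrightarrow{1-\phi_v}M]\to R\Gamma_{+,S\cup\{v\}}(M)\to R\Gamma_{+,S}(M)$.
\end{proof}

We will need the following case of the computation of $SK_1$ by Chinburg, Pappas and Taylor \cite{CPT}, which extends that of Oliver. Let $G$ be a finite group and $\cW$ the ring of Witt vectors of an algebraically closed field of characteristic $p$. Then
\begin{equation}\label{sk1}
SK_1(\cW[G])=0.
\end{equation}
In other words, an invertible matrix over $\cW[G]$ with determinant $1$ in every representation of characteristic zero is trivial in $K_1$. (They describe this group as the coinvariants of a Frobenius-semilinear operator on a $\cW$-module of finite length, and such coinvariants vanish by Lang's theorem.)

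\begin{lma}
Let $u\in\Lambda^\times$ and $S'\supset S$. Suppose that $\det(u|V)=1$ for all totally odd Artin representations $V$ split by $\cK$ with $L_{S',T}(V,0)\ne0$. Then $\det(u|M)=1$ for all families $M$ split by $\cK$.
\end{lma}
\begin{proof}
We may assume $A$ is finite, so that $M\otimes\cN$ factors through a finite quotient $G$ of $\cG$. By cyclotomic continuation, $\det\rho(u)=1$ for all representations $\rho$ of $G$ in characteristic zero. By \eqref{sk1}, $\det(u|M)$ becomes $1$ in $A\otimes\cW$, and $A$ injects into this ring.
\end{proof}

\subsection{The theorem of Dasgupta, Kakde and Silliman}
Let $M$ be an Artin lattice split by $K\subset\cK$, and put $G=\Gal(K/F)$ and $V=M[1/p]$. By duality over $K$, the $\Zp$-dual of $H^2_c(\Zp[G])$ is the group of classes in $H^1(\cO_{K,\Sigma},\Zp(1))$ that are trivial above $T$. By Kummer theory this is $\Zp\otimes\cO_{K,S,T}^\times$. As $H^2_c$ is right exact, we get
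\begin{equation}\label{dual}
\Hom_O(H^2_c(M),O)=\mathcal U_M,\qquad u(\partial z)=\langle z,u\rangle_v\quad\text{for }z\in H^1(G_v,M\otimes J).
\end{equation}
Finiteness of ray class groups shows that $\partial$ maps $\bigoplus_{v\in S}V^{G_v}$ isomorphically onto $H^1_c(V)$. The map $x\mapsto\partial(\kappa_{ur}x)$ from this sum to $H^2_c(V)$ is dual, up to sign, to the divisor map on $S$-units, so it is also an isomorphism. Moreover $H^i_c(V)=H^i_+(V)$.

Given a presentation $\Phi$, choose an endomorphism $\Psi$ of $V^l$ that induces the map $\partial x\mapsto-\partial(\kappa_{ur}x)$ from $\ker\Phi$ to $\mathrm{coker}\,\Phi$. Define a nonzero number $\dets(\Phi|V)$, independent of $\Psi$, by
\[
\det(\Phi+t\Psi)=\dets(\Phi|V)\,t^r+O(t^{r+1}).
\]
The same definition gives $\dets(\Phi_c|V)=2^{d\dim V}\dets(\Phi|V)$. We put
\[
f_\Phi(V)=L^*_{S,T}(V)/\dets(\Phi_c|V),
\]
and call $\Phi$ \emph{normalized} if $f_\Phi(V)=1$ for all totally odd Artin representations $V$ split by $\cK$. Multiplying a column of $\Phi$ by a unit $u$ divides $f_\Phi(V)$ by $\det(u|V)$.

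The function $f_\Phi$ is multiplicative in direct sums. It is also compatible with induction. Indeed, let $U\subset\cG$ be open, with fixed field $F_U$. By Shapiro's lemma $\Phi$, viewed as a matrix over $\Zp[[U]]$, is a presentation over $F_U$. If $w|v$ has residue degree $f_w$, then $\log\N w=f_w\log\N v$, and the character $\kappa_{ur}$ at $v$ restricts to $f_w$ times the one at $w$. So on passing from $V$ to $\Ind V$, the numerator and denominator of $f_\Phi$ are both multiplied by $\prod_w f_w^{\dim V^{G_w}}$.

\begin{prp}[{\cite[Theorem 1 and \S1.1]{DKS}}]
Let $K\subset\cK$ be a finite abelian CM extension of $F$ with group $G$. There is a unit $y$ of $\Zp[G]/(1+c)$ such that $\chi(y)=f_\Phi(\chi)$ for every odd character $\chi$ of $G$.
\end{prp}

This is the $p$-part of the minus part of the leading term conjecture of \cite{BKS}, written in a basis. The complex used there is, after tensoring with $\Zp$, the shifted linear dual of $R\Gamma_c(\Zp[G])$; see \cite[\S2]{BKS} and \cite[\S3]{BF}. On odd components the Dirichlet regulator is the divisor map weighted by the numbers $\log\N v$, which we have cancelled from both sides. The conjecture does not depend on $S$, and this determines the sign in the definition of $\Psi$. With our sign, the new block in Lemma 1.iii contributes $1$ to $\dets$ when $\chi(\phi_v)=1$, as does the new Euler factor to $L^*_{S,T}$.

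\subsection{The leading term}
In this subsection we assume that normalized presentations exist for all $S$ and $\cK$, which is Theorem 2 below. We deduce all of Theorem 1 except the uniqueness.

Given a family $M$, choose a tower that splits it and a normalized presentation $\Phi$, and put
\[
\cL_S(M)=\det(\Phi|M),\qquad\text{so that}\qquad L_{p,S}(M)=\det(\Phi_c|M).
\]
A normalized presentation for a tower projects to one for any smaller tower. Two normalized presentations for the same tower differ by a unit to which Lemma 2 applies. Hence $\cL_S(M)$ is independent of the choices, and (L1) and (L3) hold. By Lemma 1, (L2) holds up to a factor $\det(u|M)$. By (L1), Lemma 2 applies to $u$ with $S'=S\cup\{v\}$. So $\cL$ is a $p$-adic $L$-function.

Now let $(M,x_1,\dots,x_r)$ be a trivial zero, and $\overline M$ the residual representation. Take for $\cK$ the largest tower that is pro-$p$ over the splitting field of $\overline M\oplus\mu_{2p}$, and fix one normalized presentation for each such tower. The same $\Phi_c$ then serves for all deformations and scalar extensions of $M$. Let $l$ be its size.

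The classes $e_i=\partial x_i$ lie in $H^1_c(M)=\ker\Phi_c\subset M^l$. The kernel of $\partial$ on $\bigoplus_{v\in S}H^0(G_v,\overline M)$ is the diagonal image of $H^0(G_\Sigma,\overline M)$, whose nonzero elements have nonzero components at the real places. So $e_1,\dots,e_r$ are residually independent, and extend to a basis $e_1,\dots,e_b$ of $M^l$. For $h_1,\dots,h_r\in M^l$, define $\varepsilon$ by
\[
\varepsilon(h_1,\dots,h_r)\,e_1\wedge\dots\wedge e_b=(-1)^r\,h_1\wedge\dots\wedge h_r\wedge\Phi_ce_{r+1}\wedge\dots\wedge\Phi_ce_b.
\]
This does not depend on the choice of $e_{r+1},\dots,e_b$. The vectors $\Phi_ce_{r+1},\dots,\Phi_ce_b$ span the image of $\Phi_c$, so $\varepsilon$ is an alternating form on $\mathrm{coker}\,\Phi_c=H^2_c(M)$. It commutes with extension of scalars.

Let $M'$ be a deformation, and lift the $e_i$ to a basis $e_i'$ of $M'^l$. For $i\le r$ we have $\Phi_ce_i'\in IM'^l$, and by \eqref{bock} its image in $M^l\otimes I/I^2$ represents $-\partial\kappa(x_i)$. Computing $\det(\Phi_c|M')$ from $\Phi_ce_1'\wedge\dots\wedge\Phi_ce_b'$ gives part i.

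Let $M$ be an Artin lattice. If the $x_i$ do not span $\bigoplus_vM^{G_v}$, then $\ker\Phi_c$ has rank greater than $r$, and both sides of ii.\ vanish. If they do, choose $\Psi$ so that $\Psi e_i=0$ for $i>r$. Then the left side of ii.\ is $\dets(\Phi_c|V)=L^*_{S,T}(V)$. This proves ii. In the second case \eqref{dual} shows that $\varepsilon$ is an $O$-multiple of $u_1\wedge\dots\wedge u_r$, which gives \eqref{explicit}.

\emph{Remark.} Suppose that $H^0(G_\Sigma,\overline M)=0$, or that some finite place of $S$ is not among the $v_i$. Then the $\partial x_i$ are residually independent in $H^1_+(M)$, and the argument works with $\Phi$ in place of $\Phi_c$. The congruence then holds for $\cL_S$ itself, with the right side of ii.\ divided by $2^{d\rk M}$. This is stronger when $p=2$.

\section{Removing the $\mu$-invariant}

\subsection{Auxiliary primes}
Write $\Zp[[\Gamma]]=\Zp[[t]]$. For $\Delta=(\Z/p^n)^m$, write the standard generators of $\Delta$ in its group ring as $1+s_1,\dots,1+s_m$, and put $\mathfrak a=(s_1,\dots,s_m)$. We call a homomorphism on $G_F$ \emph{even} if it kills all complex conjugations.

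\begin{prp}
Let $G$ be a finite quotient of $\cG$. There is an integer $m\ge1$ with the following property. Whenever $p^n>m$, there are a set $S_n\supset S$ and an even homomorphism $\psi_n:G_F\to\Delta_n=(\Z/p^n)^m$, unramified outside $S_n$, such that
\[
\det\big(\Fp[G]\otimes\gamma\psi_n\big)(\Phi_n)\notin\mathfrak a^{m+1}\quad\text{in }\Fp((t))[\Delta_n].
\]
Here $\Phi_n$ is any presentation for $S_n$ and for the compositum $\cK_n$ of $\cK$ with the field cut out by $\psi_n$.
\end{prp}
\begin{proof}
Let $k$ be a finite splitting field for $G$ of characteristic $p$, and $\bar\rho$ a simple $k[G]$-module. Put
\[
A=k[[t]],\qquad M=\bar\rho\otimes\cN^{-1}\gamma,\qquad M^*=\Hom_A(M,A)(1),\qquad H^i=H^i_+(M)[1/t].
\]
The spaces $H^1$ and $H^2$ have the same dimension $\mu=\mu(\bar\rho)$ over $k((t))$. No finite prime splits completely in $F_\infty$, so $M[1/t]$ and $M^*[1/t]$ have no $G_v$-invariants for finite $v$. It follows that $H^1$ injects into $H^1(G_\Sigma,M)[1/t]$, and by Lemma 1.iii that the $H^i$ do not change when $S$ is enlarged.

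Let $\psi:G_F\to\Z/p^n$ be even and unramified at $T$. After enlarging $S$, the deformation $M\otimes(1+s\psi)$ over $A[s]/s^2$ gives a connecting map $\beta_\psi:H^1\to H^2$.

\smallskip
\emph{Claim. If $x\in H^1$ and $\lambda:H^2\to k((t))$ are nonzero, then $\lambda(\beta_\psi x)\neq0$ for some $\psi$.}
\smallskip

Grant this. Suppose a linear combination $\beta$ of the $\beta_\psi$ is not invertible, and apply the claim with $\beta x=0$ and $\lambda\beta=0$. Then $\beta+a\beta_\psi$ has larger rank than $\beta$ for suitable $a\in k((t))$. So there are $\mu$ characters $\psi^{(i)}$ for which $\det(\sum s_i\beta_{\psi^{(i)}})$ is a nonzero form of degree $\mu$. Twist $M$ by these characters, and choose bases in which the presentation is $0_\mu\oplus1$ modulo $\mathfrak a$. Modulo $\mathfrak a^{\mu+1}$, its determinant is a nonzero multiple of this form. Adding further primes and characters does not increase the order of vanishing. Now take $m\geq\sum\mu(\bar\rho)$, summed over the composition factors of $k[G]$, and use all these characters at once. Orders of vanishing up to $m$ add under multiplication, because $p^n>m$. This gives the proposition.

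To prove the claim we first describe $\lambda$. The space $H^2$ injects into the $H^2$ with compact supports at the finite places of $S$ only. By Poitou--Tate duality \cite[\S\S5.7, 6.9]{Ne}, cup product identifies the dual of the latter with the $H^1$ of $M^*[1/t]$ with compact supports at $T$ and, using Tate cohomology, at the real places. The classes there that vanish in $H^1(G_\Sigma,M^*)[1/t]$ come from the groups $\widehat H^0$ at real places. They pair trivially with $H^2$, whose elements restrict to zero at those places. So after scaling, $\lambda$ is cup product with a class whose underlying cocycle $u:G_\Sigma\to M^*$ is not torsion in cohomology. In particular $\lambda$ is defined over $A$, and is compatible with enlarging $S$ and with reduction modulo powers of $t$. For a prime $q$ added to $S$ it satisfies $\lambda(\partial z)=\pm\langle z,u\rangle_q$. We also scale $x$ so that it comes from $H^1_+(M)$, and write $x:G_\Sigma\to M$ for the underlying cocycle.

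Choose a finite set $S_0$ of primes generating the class group of $F$. Let $L_0/F$ be a finite Galois extension which splits $\bar\rho$ and contains all $p^n$-th roots of all $S_0$-units. Put $L=L_0F_\infty$, and choose $g\in G_{L_0}$ with $\gamma(g)\neq1$. Then $g$ is central in $\Gal(L/F)$, and acts on $M$ and $M^*$ by the scalars $\gamma(g)$ and $\gamma(g)^{-1}$. Hence the cohomology of $\Gal(L/F)$ with these coefficients is torsion, and $x$ and $u$ restrict to nonzero $G_F$-equivariant homomorphisms on $G_L$. As $\bar\rho$ is absolutely irreducible, their images span $M[1/t]$ and $M^*[1/t]$.

Let $(\ ,\ )$ be the pairing of $M$ with $M^*$. There is a $\sigma\in G_L$ with $(x(\sigma),u(\sigma))\ne0$. For otherwise
\[
(x(\sigma),u(\tau))+(x(\tau),u(\sigma))=0\qquad(\sigma,\tau\in G_L).
\]
Replacing $\sigma$ by $g\sigma g^{-1}$ multiplies the two terms by the distinct scalars $\gamma(g)^{\pm1}$. So both terms would vanish identically, which is impossible.

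Choose $C$ with $(x(\sigma),u(\sigma))\not\equiv0\pmod{t^C}$. By Chebotarev's theorem there is a prime $q\notin\Sigma\cup S_0$, split completely in $L_0$, such that $\gamma$, $x$ and $u$ have the same values at $\phi_q$ as at $\sigma$ modulo $t^C$. Since $q$ splits in $L_0$, there is a surjection $\cO_{F_q}^\times\to\Z/p^n$ that kills the $S_0$-units. Extend it trivially to the other components of the $S_0$-id\`eles. It descends to the id\`ele class group, and gives an even character $\psi$ that is totally ramified at $q$ and unramified elsewhere.

The element $\phi_q$ acts on $M$ by a scalar $1+e$ with $0\neq e\in t^CA$. As $x$ is unramified at $q$, the restriction of $ex$ to $G_q$ is the coboundary of $x(\phi_q)$. So $ex$ lifts to a class in $H^1_{+,S\cup\{q\}}(M)$ whose reduction modulo $t^C$ is $\partial$ of the vector $x(\sigma)\in H^0(G_q,M/t^C)$. By \eqref{bock},
\[
\lambda(\beta_\psi(ex))\equiv\pm\langle\psi\cdot x(\sigma),u\rangle_q\pmod{t^C}.
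\]
Modulo $t^C$, the group $G_q$ acts trivially on both modules. The character $\psi$ is ramified modulo $p$, and $u$ is unramified with value $u(\sigma)$ at $\phi_q$. So the right side is a unit multiple of $(x(\sigma),u(\sigma))$, which is nonzero.
\end{proof}

\subsection{A generic twist}
We now let $n$ tend to infinity. Let $\cE$ be the $p$-adic completion of $\Zp[[t]][1/t]$. Fix a non-principal ultrafilter on the integers $n$ with $p^n>m$, and let $\cO$ be the $p$-adic completion of the ultrapower of $\cE$. This is a complete discrete valuation ring with uniformizer $p$. Write $s=(s_1,\dots,s_m)$. For $n\ge j$ the ring $\cE[\Delta_n]$ surjects onto $\cE[[s]]/(p,s)^j$, whose ultrapower is $\cO[[s]]/(p,s)^j$. We obtain a ring homomorphism
\[
\ulim:\prod_n\cE[\Delta_n]\longrightarrow\cO[[s]].
\]
The completed localization of $\cO[[s]]$ at $(p)$ is a Cohen ring. It therefore embeds in the Witt vectors $\cW$ of an algebraic closure $\Omega$ of its residue field. The maps
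\begin{equation}\label{inj}
\Zp[[t]]\to\cO\quad\text{and}\quad\cO[[s]]\to\cW
\end{equation}
are injections of torsion-free rings which remain injective modulo $p$. Hence they remain injective after tensoring with any finitely generated $\Zp$-module. Proposition 2 gives
\begin{equation}\label{unit}
\ulim\det\big(\Fp[G]\otimes\gamma\psi_n\big)(\Phi_n)\neq0\quad\text{in }\Omega,
\end{equation}
and the same is then true for each composition factor of $\overline{\mathbb F}_p[G]$.

\subsection{Uniqueness of the $p$-adic $L$-function}
Let $\cL$ be as in \S2.3, and let $\cL'$ be any $p$-adic $L$-function. By (L3) both commute with extension of scalars. So it suffices to prove $\cL_S(M)=\cL_S'(M)$ when $A$ is finite. Choose a tower splitting $M$, and a finite quotient $G$ of $\cG$ through which $M\otimes\cN$ factors. Apply Proposition 2. Let $\Phi_n$ be a normalized presentation for $(S_n,\cK_n)$, and $\Phi_n'$ a matrix giving $\cL'_{S_n}$ on $\cK_n$. Map both to the semilocal ring $R_n=\cE[\Delta_n][G]$.

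Let $\rho$ be a representation of $G$ over $O$. By (L1) and cyclotomic continuation, $\Phi_n$ and $\Phi_n'$ have the same determinant on $\rho\otimes\gamma\psi_n$. This holds in particular for the regular representation, hence also for its reduction $\Fp[G]$. By Proposition 2, both matrices therefore have cokernel of dimension at most $m$ over $\Fp((t))$ after reduction modulo $(p,\mathfrak a)$.

Modulo the radical of $R_n$, and after a change of bases, each matrix thus contains an identity block that omits at most $m$ rows and columns. Lift the change of bases to $R_n$ and clear this invertible block by elementary operations. Absorb the resulting unit into one column, and add an identity block if necessary. In this way we replace $\Phi_n$ and $\Phi_n'$ by $m\times m$ matrices over $R_n$, without changing their determinants in any representation.

We can now form $\ulim\Phi_n$ and $\ulim\Phi_n'$ over $\cO[[s]][G]$. By \eqref{unit} both are invertible over $\cW[G]$. They have the same determinants in characteristic zero, so by \eqref{sk1} they have the same class in $K_1(\cW[G])$. Their determinants on $M\otimes\cN$ therefore agree in $A\otimes\cW$, and by \eqref{inj} in $A\otimes\cO[[s]]$.

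Put $s=0$. Since $A\otimes\cO$ is the ultrapower of $A((t))$, there is an $n$ for which $\cL_{S_n}(M\otimes\gamma)=\cL'_{S_n}(M\otimes\gamma)$ in $A((t))$. The Euler factors of $M\otimes\gamma$ are units of $A((t))$, so (L2) gives $\cL_S(M\otimes\gamma)=\cL'_S(M\otimes\gamma)$ in $A[[t]]$. Putting $t=0$ proves the uniqueness.

\section{A normalized presentation}

It remains to prove the following. We will use Proposition 2 and \S3.2, but not \S2.3 or \S3.3.

\begin{thm}
For every $S$ and every tower $\cK$ there is a normalized presentation.
\end{thm}

\subsection{Reductions}
A \emph{system} is a collection $x=(x_U)$ with $x_U\in\Qp\otimes\Zp[[U^{ab}]]$, indexed by the open subgroups $U$ of $\cG$. A square matrix $\Phi$ over $\Lambda$ gives a system $\Det\Phi$, characterized by $\eta((\Det\Phi)_U)=\det(\Ind_U^\cG\eta)(\Phi)$ for all characters $\eta$ of $U$.

Fix a presentation $\Phi$. Apply Proposition 1 over $F_U$ and pass to the limit over abelian extensions; the units at finite level are unique, hence compatible. We get a system $y$ of units $y_U\in\Zp[[U^{ab}]]^\times$ such that
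\[
(\chi\cN)(y_U)=f_\Phi(\Ind\chi)
\]
for all odd finite order characters $\chi$ of $\Gal(\cK/F_U)$. By Brauer's theorem, the representations $\Ind\chi$ generate the group of totally odd virtual Artin representations split by $\cK$. So Theorem 2 will follow if $y=\Det u$ for some $u\in\Lambda^\times$.

Call a system of units \emph{inductive} if $\Ind_U^\cG\eta\mapsto\eta(x_U)$, for $\eta$ of finite order, extends to a homomorphism on the group of virtual Artin representations of $\cG$. The system $y$ is inductive. Indeed, suppose $\sum n_i\Ind_{U_i}^{\cG}\eta_i=0$. Then $\prod(\eta_i\theta)(y_{U_i})^{n_i}=1$ for every character $\theta$ of $\Gamma$ such that $\theta\cN^{-1}$ has finite order. By cyclotomic continuation this also holds for $\theta=1$.

Let $a>1$ be an integer prime to $S$ and to the discriminant of $F$. Let $\sigma_a$ be the system whose $U$-component is the Artin symbol of the ideal $a\cO_{F_U}$, normalized so that primes go to geometric Frobenius elements. By \cite{DR} there is a system $\zeta^a$ with
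\begin{equation}\label{dr}
(\eta\cN^k)(\zeta^a_U)=\big(1-(\eta\cN^k)(\sigma_{a,U})\big)\,2^{-[F_U:\Q]}L_S(\eta,1-k)
\end{equation}
for all $k\ge1$ and all finite order characters $\eta$ of $\Gal(\cK/F_U)$ with $\eta(c)=(-1)^k$. Put $\delta=\prod_{v\in T}(1-\phi_v)\in\Lambda$, in any order. Then
\begin{equation}\label{key}
y\cdot(1-\sigma_a)\cdot\Det\Phi=\zeta^a\cdot\Det\delta.
\end{equation}
To check this, evaluate at a character $\chi\cN$. If $L_{S,T}(\chi,0)=0$ then both sides vanish, and otherwise the equation is the definition of $f_\Phi$.

\subsection{Congruences}
Let $Q$ be a finite $p$-group acting on a finite abelian group $X$, trivially on the prime-to-$p$ part. To a finite $Q$-set $Z$ with an equivariant map $\pi:Z\to X$, attach the element
\[
[Z]=\Big(\sum_{z\in Z^H}\pi(z)\Big)_{H}\in\widetilde B:=\prod_{H\le Q}\Zp[X].
\]
The $\Zp$-span $B=B(Q,X)$ of these elements is a subring of $\widetilde B$, as one sees by taking products of sets. It is a crossed Burnside ring in the sense of \cite{OY}.

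\begin{lma}
\begin{itemize}
\item[i.] If $Q$ acts trivially on $\Delta$, then $B(Q,X\times\Delta)=B[\Delta]$.
\item[ii.] If $b\in B$ has $b_H=0$ for all $H\ne1$, then $b_1\in\tr_Q\Zp[X]$, where $\tr_Q=\sum_{g\in Q}g$.
\item[iii.] Every homomorphism from $B$ to an algebraically closed field of characteristic $p$ is $b\mapsto\eta(b_Q)$ for some character $\eta$ of $X$.
\end{itemize}
\end{lma}
\begin{proof}
For i., an equivariant map from a transitive set to $\Delta$ is constant. For ii., write $b$ as a combination, with nonzero coefficients, of pairwise non-isomorphic transitive pairs $(Z,\pi)$. Let $H$ be a stabilizer of maximal order among them. The pairs with $Z\cong Q/H$ contribute to $b_H$ nonzero elements with disjoint supports, and the others contribute nothing. So $H=1$, and all the sets are free. For iii., extend the homomorphism to $\widetilde B$, which is finite over $B$. It then has the form $b\mapsto\eta(b_H)$. The character $\eta$ kills the $p$-part of $X$, so $\eta\circ\pi$ is constant on orbits. An orbit with more than one element has a number of $H$-fixed points divisible by $p$. Hence $\eta(b_H)=\eta(b_Q)$.
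\end{proof}

A \emph{test datum} consists of open subgroups $U_0\triangleleft U$ of $\cG$ with $Q=U/U_0$ a $p$-group, a group $X$ as above, and a continuous $Q$-equivariant homomorphism $\alpha:U_0^{ab}\to X$. For $H=W/U_0\le Q$, let $\alpha_W:W^{ab}\to X$ be the transfer followed by $\alpha$. For a system $x$, let $\alpha(x)$ be the tuple with $H$-component $\alpha_W(x_W)$. We call $x$ \emph{congruent} if $\alpha(x)\in B$ for every test datum. Congruent systems form a ring. The system $\sigma_a$ is congruent: transfer corresponds to extension of ideals, so $\alpha(\sigma_a)$ comes from a set with one element.

\begin{lma}
For every square matrix $\Phi$ over $\Lambda$, the system $\Det\Phi$ is congruent.
\end{lma}
\begin{proof}
View $\Phi$ as a matrix over $\Zp[[U]]$ and divide by the kernel of $\alpha$ on $U_0$. We may thus assume that $\cG=U$ is finite. By continuity we may also assume that the entries of $\Psi=1-\Phi$ are sums of group elements. We show that the tuple of polynomials
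\[
\big(\alpha_W(\Det(1-t^{|H|}\Psi)_W)\big)_H
\]
has coefficients in $B$; the lemma follows on putting $t=1$.

Regard $\Psi$ as a directed graph with edges labelled by $U$. In any representation we have the Euler product $\det(1-t\Psi)=\prod_w\det(1-t^{|w|}g_w)$, as one checks by taking logarithms. Here $w$ runs over primitive closed paths up to rotation, $|w|$ is the length, and $g_w$ is the product of the labels. So we may take $\Psi$ to be a single element $g$. Then
\[
\Det(1-tg)_W=\prod_{x\in\langle g\rangle\backslash U/W}(1-t^{m_x}x^{-1}g^{m_x}x),
\]
where $m_x$ is the length of the orbit of $xW$ under $g$.

Let $n$ be the order of $g$ in $Q$. Let $Z$ be the free commutative monoid on the $Q$-set $\langle g\rangle\backslash U/U_0$. Give each generator degree $n$, and define $\pi$ multiplicatively by $\pi(x)=\alpha(x^{-1}g^nx)$. The monoid $Z^H$ is free on the $H$-orbits of generators, which are indexed by $\langle g\rangle\backslash U/W$. The orbit of $x$ has total degree $m_x|H|$, and by the usual formula for the transfer its image under $\pi$ is $\alpha_W(x^{-1}g^{m_x}x)$. If $Z_j$ denotes the set of elements of degree $j$, our tuple is therefore the inverse of $\sum_j[Z_j]t^j\in1+tB[[t]]$.
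\end{proof}

For the next lemma we recall the $q$-expansion principle over $\Q$ \cite[(0.2), (0.3)]{DR}, which holds for all $p$. Let $f\in M_w(\Gamma_1(D),\Qp)$ have all its non-constant coefficients in $\Zp$, and let $a>0$ be prime to $pD$. Then $f-a^w\langle a\rangle f$ has constant term in $\Zp$.

\begin{lma}
The system $\zeta^a$ is congruent.
\end{lma}
\begin{proof}
Fix a test datum, put $F_0=F_{U_0}$, and let $k\geq4$ be even. For $H=W/U_0$, view $\alpha_W$ as a function on the ideals of $F_W$ prime to $S$, so that $\alpha_W(\mathfrak b)=\alpha(\mathfrak b\cO_{F_0})$. Take the Hilbert Eisenstein series over $F_W$ of weight $k|H|$ attached to $\alpha_W$ \cite[(6.1)]{DR}. Restrict it to the diagonal, and replace $q$ by $q^{|H|}$. The result is
\[
E_H=2^{-[F_W:\Q]}L_S(\alpha_W,1-k|H|)+\sum_{(\nu,\mathfrak b)}\alpha_W(\mathfrak b)\,\N\mathfrak b^{k|H|-1}q^{\mathrm{Tr}_{F_0/\Q}\nu}.
\]
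Here $\mathfrak b$ runs over the integral ideals of $F_W$ prime to $S$, and $\nu$ over the totally positive elements of $\mathfrak b$. These are elliptic modular forms with coefficients in $\Q[X]$. They have the same weight $w=k[F_0:\Q]$, and a common level $D$ prime to $a$. On each of them $\langle a\rangle$ acts as multiplication by $\alpha(a\cO_{F_0})$.

We claim that the non-constant coefficients of the tuple $E=(E_H)$ lie in $B$. For $j>0$, let $Z$ be the finite $Q$-set of pairs $(\nu,\mathfrak b)$ for the field $F_0$ with $\mathrm{Tr}\,\nu=j$, and put $\pi(\nu,\mathfrak b)=\alpha(\mathfrak b)$. As $F_0/F_U$ is unramified outside $S$, the pairs for $F_W$ form the subset $Z^H$. Consider an orbit in $Z$, generated by a pair with stabilizer $H_1$. Let $b$ be the norm of its ideal, viewed as an ideal of the fixed field of $H_1$. Each $H$-fixed point $z$ of the orbit contributes
\[
\pi(z)\,b^{k|H_1|}\,b^{-|H_1|/|H|}
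\]
to the coefficient of $q^j$ in $E_H$. Now let $b'$ be a positive integer. The $Q$-set $Q\times_{H_1}\mathrm{Map}(H_1,\{1,\dots,b'\})$ maps to the orbit, with $b'^{\,|H_1|/|H|}$ points fixed by $H$ above each such $z$. Letting $b'$ tend to $b^{-1}$ in $\Zp$ proves the claim.

Let $E(0)$ be the constant term of $E$. Apply the $q$-expansion principle to $\ell(E)$, for every linear form $\ell:\widetilde B[1/p]\to\Qp$ with $\ell(B)\subset\Zp$. This shows that $(1-a^w\alpha(a\cO_{F_0}))E(0)\in B$. By \eqref{dr}, the $H$-component of this element is $(\alpha_W\cN^{k|H|})(\zeta^a_W)$. Taking $k=2(p-1)p^i$ and letting $i\to\infty$ gives $\alpha(\zeta^a)\in B$.
\end{proof}

So every factor of \eqref{key} other than $y$ is congruent. The generic twist lets us divide.

\begin{prp}
The system $y$ is congruent.
\end{prp}
\begin{proof}
Fix a test datum. Replacing $F$ by $F_U$, we may assume $U=\cG$. Apply Proposition 2 to the quotient $G$ of $\cG$ by the kernel of $\alpha$ on $U_0$. Let $y^{(n)}$ be the system attached to $\Phi_n$. By Lemma 1, we may multiply a column of $\Phi_n$ by a unit so that
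\[
\det(\Phi_n|M)=\det(\Phi|M)\prod_{v\in S_n\setminus S}\det(1-\phi_v|M)
\]
for all $M$ split by $\cK$. Then $f_{\Phi_n}(V)=f_\Phi(V)$ for all $V$ split by $\cK$ with $L_{S_n,T}(V,0)\neq0$. By cyclotomic continuation, $y^{(n)}$ projects to $y$.

Consider the homomorphism $\alpha^{(n)}=(\alpha,\gamma,\psi_n)$ to $X\times\Gamma\times\Delta_n$, which is a limit of test data for $\cK_n$. By Lemma 3.i it sends congruent systems into $B[[\Gamma]][\Delta_n]$. Choose an integer $a_n$ for $S_n$ as in \S4.1, and put
\[
\mathbf y=\ulim\alpha^{(n)}(y^{(n)}),\qquad\mathbf b=\ulim\alpha^{(n)}\big((1-\sigma_{a_n})\Det\Phi_n\big).
\]
These lie in $\widetilde B\otimes\cO[[s]]$. By \eqref{key} and Lemmas 4 and 5, both $\mathbf b$ and $\mathbf{yb}$ lie in $B\otimes\cO[[s]]$.

We claim that $\mathbf b$ is a unit of $B\otimes\cW$. By Lemma 3.iii, we must show that $\eta(\mathbf b_Q)\ne0$ in $\Omega$ for every character $\eta:X\to\overline{\mathbb F}_p^\times$. Write $\eta\circ\alpha_U=\xi^{|Q|}$, where $\xi$ is a character of $G$ in characteristic $p$. Composing $\gamma$ or $\psi_n$ with the transfer from $U$ to $U_0$ raises it to the power $|Q|$. Since we are in characteristic $p$, it follows that $\eta(\mathbf b_Q)$ is the $|Q|$-th power of
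\[
\ulim\big(1-(\xi\gamma\psi_n)(\sigma_{a_n})\big)\cdot\ulim\det(\xi\gamma\psi_n)(\Phi_n).
\]
The first factor is nonzero at $s=0$, because $\gamma(\sigma_{a_n})\neq1$. The second is nonzero by \eqref{unit}. This proves the claim.

Hence $\mathbf y\in B\otimes\cW$. Tensoring the second map of \eqref{inj} with $\widetilde B/B$, we get $\mathbf y\in B\otimes\cO[[s]]$. At $s=0$ the sequence defining $\mathbf y$ is constant, with value $(\alpha,\gamma)(y)\in\widetilde B[[t]]$. The first map of \eqref{inj} now shows that this element lies in $B[[t]]$. Putting $t=0$ gives $\alpha(y)\in B$.
\end{proof}

\subsection{Construction of the unit}
The notions of inductive and congruent system make sense for any finite group $G$. They pass to subgroups and quotients, and the proof of Lemma 4 still applies. Write $R(G)$ for the group of virtual representations of $G$ over $\overline{\Q}_p$.

\begin{prp}
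Let $G$ be a finite group, and $y$ an inductive and congruent system of units $y_U\in\Zp[U^{ab}]^\times$. Then $y=\Det u$ for some $u\in\Zp[G]^\times$.
\end{prp}
\begin{proof}
Let $f:R(G)\to\overline{\Z}_p^\times$ be the associated homomorphism. We are free to divide $y$ by any $\Det u$.

\emph{Step 1.} Suppose $G=C\times P$, with $P$ a $p$-group and $C$ cyclic of order prime to $p$. We use induction on $|P|$. If $P$ is abelian, take $u=y_G$. Otherwise choose a non-central element $g_0$ of the second centre of $P$ with $g_0^p$ central, and an $h\in P$ not commuting with it. Then $hg_0h^{-1}=zg_0$, where $z$ is central of order $p$. By induction we may assume that $f$ is trivial on $R(G/\langle z\rangle)$. Then
\[
y_W\in1+(1-z)\Zp[W^{ab}]\quad\text{whenever }z\in W.
\]
Let $C\langle z\rangle\subset U_0\triangleleft U$, and let $\alpha$ be the identity of $U_0^{ab}$. For $W\ne U_0$ the transfer sends $z$ to $z^{[W:U_0]}=1$, so $\alpha_W(y_W)=1$. Lemma 3.ii gives
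\begin{equation}\label{trace}
y_{U_0}\in1+\tr_{U/U_0}\Zp[U_0^{ab}].
\end{equation}
We also note that $(1-z)^n/n!\in(1-z)\Zp[z]$ for $n\ge1$. Indeed, this ideal maps isomorphically onto $(1-\zeta_p)\Zp[\zeta_p]$, and $\mathrm{ord}_p(n!)\le(n-1)/(p-1)$.

Write $\log_pf(\rho)=\sum_{[g]}\ell_g\tr\rho(g)$, with the sum over conjugacy classes. We show that $\ell_g\in\Zp$. Let $U$ be the centralizer of $g$, and $U_0=\langle C,z,g\rangle$. By the formula for induced characters, the coefficient of $g$ in $\log y_{U_0}$ is $[U:U_0]\ell_g$. If $U=U_0$, this logarithm is integral because $y_{U_0}\equiv1\pmod{1-z}$. Otherwise $U_0$ is a proper central subgroup of $U$, so \eqref{trace} gives $y_{U_0}\equiv1$ modulo $[U:U_0]$. Then $\log y_{U_0}$ is divisible by $[U:U_0]$, also when $p=2$. In both cases $\ell_g\in\Zp$.

The element $\sum\ell_g[g]$ of the free $\Zp$-module on the conjugacy classes vanishes on passing to $G/\langle z\rangle$. So it is the image of $(1-z)x$ for some $x\in\Zp[G]$. Since $g_0$ and $zg_0$ are conjugate, we may alter $x$ by an element of $\Zp[C]g_0$. We may therefore take $x$ in the kernel of $\Zp[G]\to\Zp[C]$, so that $x$ is topologically nilpotent. Then
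\[
u=\sum_{n\ge0}\frac{(1-z)^n}{n!}x^n\in1+(1-z)\Zp[G]
\]
satisfies $\log_p\det\rho(u)=\log_pf(\rho)$ for all $\rho$. After dividing by $\Det u$, the values of $f$ are roots of unity, and \eqref{trace} still holds.

We claim that now $y_{U_0}=1$ for every $U_0\supset C\langle z\rangle$. For $U_0=G$ this holds because $z$ is a commutator. Otherwise choose $U\triangleright U_0$ with $[U:U_0]=p$, and write $U_0^{ab}=C\times Y$. Apply a character of $C$ to $y_{U_0}$. We get an element $y'\in O[Y]$ of augmentation $1$, where $O$ is unramified. Its character values are $p$-power roots of unity, so its coefficients lie in $O\cap\Z[\mu_{p^\infty},1/p]=\Z$. By Parseval's identity, $y'$ is an element of $Y$. By \eqref{trace}, the coefficient of the identity in $y'-1$ is divisible by $p$. Hence $y'=1$, which proves the claim. Every irreducible representation of $G$ is induced from a character of such a $U_0$, so $f=1$.

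\emph{Step 2.} Now let $G$ be arbitrary, and $m$ the prime-to-$p$ part of its order. Put $O=\Zp[\mu_m]$, with residue field $k$. By Brauer's theorem, $f$ commutes with $\Gal(\overline{\Q}_p/\Qp)$. Taylor's fixed point theorem \cite[Ch.~8]{Ta} says that such a homomorphism lies in $\Det\Zp[G]^\times$ as soon as it lies in $\Det O[G]^\times$. Write $f=f_0f_1$, where $f_0$ takes values in the roots of unity of order prime to $p$, and $f_1$ in the principal units. The group $\Det O[G]^\times$ is compact, so it contains the corresponding two parts of each of its elements.

By \cite[Theorem 28]{Se}, we have $m=\sum\pm\Ind_{G_i}^G\theta_i$, where the $G_i$ are as in Step 1 and the $\theta_i$ are representations over $O$. If $u_i\in\Zp[G_i]^\times$ is given by Step 1, then
\[
f(\rho)^m=\prod_i\det(\theta_i\otimes\rho)(u_i)^{\pm1}.
\]
The $i$-th determinant is that of the invertible matrix over $O[G]$ obtained from $u_i$ by $g\mapsto\theta_i(g)g$. So $f^m\in\Det O[G]^\times$, and as $m$ is prime to $p$, also $f_1\in\Det O[G]^\times$.

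The decomposition map from $R(G)$ to the Grothendieck group of $k[G]$-modules is surjective \cite[Theorem 33]{Se}. Its kernel is generated by the $\Ind_U^G(\eta-\eta')$ with $\eta$ and $\eta'$ characters having the same reduction \cite[Proposition 1.8]{De}. As $y_U$ is integral, $f_0$ kills these elements. The values of $f$ lie in $\Qp(\mu_{|G|})$, whose residue field is $k$. So $f_0$ is given by an element of $k^\times$ for each simple $k[G]$-module. Since $k$ is a splitting field, $O[G]^\times$ surjects onto the product of the general linear groups of these modules. Thus $f_0$ is the prime-to-$p$ part of some $\Det u$, and lies in $\Det O[G]^\times$.
\end{proof}

By Propositions 3 and 4, for each finite quotient $G$ of $\cG$ there is a $u\in\Lambda^\times$ such that $\Det u$ and $y$ have the same image at the level of $G$. The sets of such $u$ are closed, and decrease as $G$ grows. By compactness they have a common element, and it satisfies $y=\Det u$. This proves Theorem 2, and with it Theorem 1. \hfill$\Box$

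\subsection{Application to the Iwasawa Main Conjecture}
The definition of $\cL$ involves only values at $s=0$, but $\cL$ interpolates the other critical values as well. If $\Phi$ is normalized then $y=1$. Evaluate \eqref{key} at the characters $\eta\cN^k$ with $k\geq2$, where no factor vanishes, and apply Brauer's theorem. We find that
\[
\det(\Phi|V\otimes\cN^{k-1})=2^{-d\dim V}L_{S,T}(V,1-k)
\]
for every Artin representation $V$ of $\Gal(\cK/F)$ on which $c$ acts as $(-1)^k$.

So a single matrix over $\Zp[[\cG]]$ presents the Selmer complex and interpolates all these values. This is the $T$-smoothed form of the existence statement in the non-commutative Main Conjecture for $\cK^+/F$, which is proved in \cite{RW2,Ka} for $p$-adic Lie extensions with $p$ odd and $\mu=0$. At finite level, Theorem 2 is Proposition 1 without the word ``abelian''. Both statements concern only Artin representations and their cyclotomic twists. By \S3.3, the determinant of $\Phi$ on every other family is also determined by the Artin $L$-values, without reference to the Selmer complex.

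\end{document}
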